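\documentclass[oneside,a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Acal}{\mathcal A}
\newcommand{\dd}{\mathrm d}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\title[Semiconcavity in the abnormal case]{On sub-Riemannian geodesics whose Jacobi curve stays in the Maslov cycle.\\ Semiconcavity and Morse--Littauer theorems in the abnormal case.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C17, 49J52, 53D12, 58E10}

\begin{document}

\begin{abstract}
By a theorem of Cannarsa and Rifford, the distance $d$ of a complete sub-Riemannian manifold without abnormal minimizers is locally semiconcave off the diagonal. We prove the converse for every smooth structure. For real-analytic structures we prove more: $d(x,\cdot)$ is semiconcave near $y\ne x$ if and only if no minimizer from $x$ to $y$ is abnormal. An analytic example shows that the pointwise form of this statement is false, as is its companion for semiconvexity and cut points. These results concern two questions of Barilari and Rizzi.

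One can view abnormal covectors as the infinite order part of the filtration that defines the partial signatures at a degenerate intersection with the Maslov cycle. The jump of the index at an isolated intersection gives a Morse--Littauer theorem: the exponential map of a real-analytic structure is not injective near any of its critical points. We show that this fails for smooth structures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the local theory of geodesics rests on a transversality property. Along a Riemannian geodesic the linearized flow turns the vertical Lagrangian subspace strictly in one direction, and the resulting path, the Jacobi curve, crosses the Maslov cycle at isolated instants and with a definite sign. In sub-Riemannian geometry the monotonicity is only weak. The Jacobi curve may be tangent to the Maslov cycle, and along an \emph{abnormal} geodesic it remains inside the cycle. Several basic regularity theorems are therefore stated for \emph{ideal} structures, those without nonconstant abnormal minimizers, and one would like to know whether this hypothesis is needed.

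The main instance is semiconcavity. Cannarsa and Rifford \cite{CR} proved that the distance of a complete ideal structure is locally semiconcave off the diagonal. This result underlies the theory of optimal transport in \cite{FR} and the interpolation inequalities of \cite{BR}. Montanari and Morbidelli \cite{MM} proved the converse for Carnot groups of step two by explicit estimates, and showed that semiconcavity also fails in the Engel group. Barilari and Rizzi \cite[(29)--(30)]{BR} then asked whether, in general, $d(x,\cdot)^2$ fails to be semiconcave exactly at the endpoints of abnormal minimizers, and fails to be semiconvex exactly where some geodesic stops minimizing. Partial answers in groups of step two are given in \cite{MM2, LZ}. To our knowledge no general converse of the Cannarsa--Rifford theorem was available.

We prove that \emph{a complete smooth sub-Riemannian structure has locally semiconcave distance off the diagonal if and only if it is ideal} (Theorem~\ref{thm:global}). For real-analytic structures, and so for all Carnot groups, we also locate the failure: \emph{$d(x,\cdot)$ is semiconcave near $y\neq x$ if and only if no minimizer from $x$ to $y$ is abnormal} (Theorem~\ref{thm:analytic}). There is no restriction on step or corank, and minimizers are not assumed to be smooth or unique; they can lose regularity and branch even in analytic structures \cite{RSS}. Failure of semiconcavity can also be understood pointwise, through second differences at $y$. In that sense both identities proposed in \cite{BR} are false, already for an analytic structure and at a point reached by a single minimizer (Theorem~\ref{thm:pointwise}). We do not decide whether Theorem~\ref{thm:analytic}, where $x$ is fixed, holds without analyticity.

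A second instance is the theorem of Morse and Littauer \cite{ML, War}, by which a Riemannian exponential map is not injective near any of its critical points. Borza and Klingenberg \cite{BK} obtained the sub-Riemannian analogue under additional hypotheses on the critical point, using Hilbert's invariant integral. We prove it at every critical point of every real-analytic or ideal structure, with a criterion that covers other smooth cases (Theorem~\ref{thm:ML}). We then show that it is false for general smooth structures (Theorem~\ref{thm:MLfalse}).

The route from a jump of the index to non-injectivity comes from Giamb\`o, Piccione and Portaluri \cite{GPP}, who built on \cite{FL, Rab}. Instead of perturbing a non transversal intersection with the Maslov cycle, they filter the intersection space by the order of vanishing of root functions. They compute the jump of the index from the \emph{partial signatures} of this filtration, and deduce bifurcation of semi-Riemannian geodesics from \cite{FPR}. Their intersections are isolated, so their filtration ends at zero. Ours need not be, and we follow the filtration down to its infinite order part $W_\infty$. In the analytic case $W_\infty$ consists of the abnormal covectors and is the same on both sides of the intersection. The finite order part has a definite sign by monotonicity, which also yields the index jump in the Morse--Littauer theorem. Abnormal covectors obstruct semiconcavity at an interior point $y$ of a minimizer, for the following reasons:
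\begin{itemize}
\item the arc after $y$ gives a smooth lower bound for the distance, on a submanifold $N$ whose conormal space consists of the abnormal covectors of that arc;
\item if these covectors are also abnormal for the arc before $y$, then moving a distance $\varepsilon$ away from $N$ changes the part of the gradient tangent to $N$ by at least $c\sqrt\varepsilon$;
\item for a semiconcave function with such a lower bound, this change is $o(\sqrt\varepsilon)$.
\end{itemize}
The comparison of the two sides of $y$ uses analytic continuation or, in the smooth case, an arc of maximal corank. The first step adapts a classical barrier construction, and the last is a form of the cocoercivity inequality of convex analysis. The monotonicity of Jacobi curves and the occurrence of intervals of conjugate instants are classical \cite{Sar, ABB}. The device of making the corank jump along a normal geodesic, used in Theorem~\ref{thm:MLfalse}, comes from Mietton and Rizzi \cite{MR}.

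Section~\ref{sec:sig} treats monotone paths of symmetric forms, and Section~\ref{sec:ext} applies them to extremals. Semiconcavity is studied in Section~\ref{sec:sc} and the exponential map in Section~\ref{sec:exp}. Appendix~\ref{sec:app} proves the known direction of the semiconcavity theorems in the local form that we use.

\section{Partial signatures at a non isolated singularity}\label{sec:sig}

Let $V$ be a finite dimensional real vector space. We regard a symmetric bilinear form on $V$ also as a map $V\to V^*$, and write $n^-$ and $n_0$ for its index and nullity. In this section $B(t)$ is a smooth path of such forms on an interval $I$, the instant $t_0$ is interior to $I$, and $K=\Ker B(t_0)$.

\subsection{Root functions and partial signatures}
The following notions are taken from \cite[Section~2]{GPP}. They make sense whether or not the degeneracy is isolated.

\begin{defin}
A \emph{root function of order at least $k\ge1$} is a smooth map $v(t)$ into $V$ with $B(t)v(t)=O(|t-t_0|^k)$. The values $v(t_0)$ of these maps form a subspace $W_k$, which carries the symmetric form
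\[
B_k\big(v(t_0),w\big)=\lim_{t\to t_0}(t-t_0)^{-k}B(t)\big(v(t),w\big).
\]
The signature $\sigma_k$ of $B_k$ is the \emph{$k$-th partial signature}. We have $K=W_1\supset W_2\supset\cdots$, and we set $W_\infty=\bigcap_kW_k$.
\end{defin}

It is proved there that, if $B$ is real-analytic and $t_0$ is an isolated degeneracy instant, then $W_{k+1}=\Ker B_k$ for all $k$, $W_\infty=\{0\}$, and for small $\varepsilon>0$
\begin{equation}\label{eq:GPP}
n^-\big(B(t_0-\varepsilon)\big)-n^-\big(B(t_0+\varepsilon)\big)=\sum_{k\ge1}\sigma_{2k-1}.
\end{equation}

\subsection{Monotone paths and one-sided kernels}
We call $B$ \emph{monotone} if $B'(t)\ge0$ for all $t$.

\begin{lem}\label{thm:signs}
If $B$ is monotone, then $B_k=0$ for $k$ even and $B_k\ge0$ for $k$ odd.
\end{lem}
\begin{proof}
Take $t_0=0$ and a root function $v$ of order at least $k$. Put $c=B_k(v(0),v(0))$, so that $B(v,v)=ct^k+O(t^{k+1})$. Differentiating, and using $B(v,v')=O(t^k)$, we get
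\[
kc\,t^{k-1}=B'(v,v)+O(t^k).
\]
Since $B'(v,v)\geq0$ for both signs of $t$, we have $c=0$ for $k$ even and $c\ge0$ for $k$ odd.
\end{proof}

To describe the infinite order part, let $K_+$ be the space of those $v\in V$ such that $B(t)v=0$ on some interval $[t_0,t_0+\varepsilon]$. Define $K_-$ in the same way with $[t_0-\varepsilon,t_0]$. Constant root functions show that $K_\pm\subset W_\infty$.

\begin{prop}\label{thm:onesided}
Let $B$ be monotone. For small $\varepsilon>0$ we have $\Ker B(t_0\pm\varepsilon)=K_\pm$ and
\[
\begin{split}
n^-\big(B(t_0+\varepsilon)\big)&=n^-\big(B(t_0)\big),\\
n^-\big(B(t_0-\varepsilon)\big)&=n^-\big(B(t_0)\big)+\dim K-\dim K_-.
\end{split}
\]
\end{prop}
\begin{proof}
Write $V=K\oplus V'$. For $t$ near $t_0$ the restriction of $B(t)$ to $V'$ is nondegenerate, of index $n^-(B(t_0))$. For $v\in K$, let $U(t)v$ be the unique vector of $v+V'$ that is $B(t)$-orthogonal to $V'$. Set $b(t)=B(t)\big(U(t)\cdot,U(t)\cdot\big)$. Then $B(t)$ is congruent to $b(t)\oplus B(t)|_{V'}$, and $\Ker B(t)=U(t)\Ker b(t)$. As $U'v\in V'$, we have
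\[
b'(t)=B'(t)\big(U(t)\cdot,U(t)\cdot\big)\ge0,\qquad b(t_0)=0.
\]
Hence $b(t)\ge0$ for $t>t_0$, and $\Ker b(t)$ increases as $t$ decreases to $t_0$. It is therefore constant on some interval $]t_0,t_0+\varepsilon]$.

Let $v$ lie in this constant kernel. On that interval $BUv=0$ and $B'(Uv,Uv)=0$. Since $B'\geq0$, also $B'Uv=0$. Differentiating $BUv=0$ gives $BU'v=0$, so $U'v=0$ because $U'v\in V'$. Thus $U(t)v=v$ and $v\in K_+$. The inclusion $K_+\subset\Ker B(t)$ for $t>t_0$ close to $t_0$ is clear.

The same argument applies for $t<t_0$, where $b(t)\le0$. The formulas for the index follow.
\end{proof}

\begin{cor}\label{thm:twosided}
If $B$ is monotone and real-analytic, then
\[
K_-=K_+=W_\infty=\bigcap_{t\in I}\Ker B(t),
\]
and the index drops across $t_0$ by $\sum_k\sigma_{2k-1}=\dim K-\dim W_\infty$.
\end{cor}
\begin{proof}
By analytic continuation, $K_-$ and $K_+$ both equal the common kernel $K_0$ of all the $B(t)$. Let $\widetilde B$ be the restriction of $B$ to a complement of $K_0$. By Proposition~\ref{thm:onesided}, $\widetilde B(t)$ is nondegenerate for $t\ne t_0$ near $t_0$. We have $W_k(B)=W_k(\widetilde B)\oplus K_0$, and the two paths have the same partial signatures. So $W_\infty=K_0$, and \eqref{eq:GPP} applies to $\widetilde B$. By Lemma~\ref{thm:signs} the even steps of the filtration are trivial and $\sigma_{2k-1}=\dim W_{2k-1}-\dim W_{2k}$. Summing gives the formula.
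\end{proof}

\section{Normal and abnormal extremals}\label{sec:ext}

\subsection{Controls and lifts}
Background for this subsection can be found in \cite[Chapters~3, 4, 8]{ABB}. Let $M$ be a connected $n$-manifold, with smooth vector fields $X_1,\dots,X_m$ satisfying H\"ormander's condition. Every sub-Riemannian structure, of constant rank or not, can be presented in this way. The structure is \emph{real-analytic} if $M$ and the $X_i$ are.

A \emph{control} on a compact interval $I$ is an element $u\in L^2(I,\R^m)$. Its trajectories solve $\dot\gamma=\sum_iu_iX_i(\gamma)$, and its energy is $J(u)=\frac12\int_I|u|^2$. The least energy of a control on $I$ steering $x$ to $y$ is $d(x,y)^2/(2|I|)$. \emph{We always assume that $d$ is complete.} Then closed balls are compact and minimizing controls exist. Their trajectories are the \emph{minimizers}. A minimizer determines its minimizing control, by strict convexity of $J$.

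Fix $u$, a trajectory $\gamma$, and $t_0\in I$. Let $\Pi_t:T_{\gamma(t_0)}M\to T_{\gamma(t)}M$ be the differential of the flow of $\sum_i u_iX_i$, and put $Y_i(t)=\Pi_t^{-1}X_i(\gamma(t))$. Trajectories depend smoothly on the initial point and on the control, and their first variations satisfy
\begin{equation}\label{eq:var}
\Pi_{t_2}^{-1}\delta\gamma(t_2)-\Pi_{t_1}^{-1}\delta\gamma(t_1)=\int_{t_1}^{t_2}\sum_i\delta u_i(t)Y_i(t)\,\dd t.
\end{equation}
A \emph{lift} is a curve of covectors $\xi(t)=\xi(t_0)\circ\Pi_t^{-1}$. In coordinates, lifts are the solutions of
\begin{equation}\label{eq:adj}
\dot\xi=-\sum_iu_i\,\xi\circ DX_i(\gamma).
\end{equation}
A lift is \emph{abnormal} if $\langle\xi,X_i\rangle=0$ for all $i$, and \emph{normal} if $\langle\xi,X_i\rangle=u_i$ for all $i$. We denote by $\Acal_t(\gamma;I)\subset T^*_{\gamma(t)}M$ the space of values at $t$ of the abnormal lifts over $I$. Its dimension is the \emph{corank}, and $\gamma$ is \emph{abnormal} on $I$ if the corank is positive. By \eqref{eq:var}, this means that the end-point map is not a submersion at $u$. An abnormal trajectory may also have normal lifts. The structure is \emph{ideal} if no nonconstant minimizer is abnormal.

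Normal lifts are the integral curves of the Hamiltonian field $\vec H$ of $H=\frac12\sum_i\langle\cdot,X_i\rangle^2$. This field is complete, by compactness of balls and linearity of \eqref{eq:adj}. The projections of its integral curves under $\pi:T^*M\to M$ are the \emph{normal geodesics}, and $\exp_x$ is the restriction of $\pi\circ e^{\vec H}$ to $T_x^*M$. We will use the fact that a sufficiently short initial arc of a normal geodesic is the unique minimizer between its endpoints \cite[Section~4.7]{ABB}.

\subsection{The Gramian and the corank}
The Gramian of a normal geodesic at $t_0$ is the monotone path of forms on $T^*_{\gamma(t_0)}M$ given by
\[
\mathcal G(t)(\xi,\xi)=\int_{t_0}^t\sum_i\langle\xi,Y_i(s)\rangle^2\,\dd s.
\]
For $t\neq t_0$, its kernel consists of the abnormal covectors of the arc between $t_0$ and $t$. Its one-sided kernels $K_\pm$ are thus the abnormal covectors of short arcs on the two sides of $t_0$.

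\begin{lem}\label{thm:corank}
Let $\gamma:\R\to M$ be a normal geodesic of a real-analytic structure. Every abnormal lift over a nontrivial interval extends to an abnormal lift over $\R$.
\end{lem}
\begin{proof}
Take $t_0$ inside the interval. The value of the lift at $t_0$ lies in $K_+$. The Gramian is real-analytic, so by Corollary~\ref{thm:twosided} this value lies in $\Ker\mathcal G(t)$ for every $t$.
\end{proof}

\subsection{A second order estimate}
Set $\Psi=\pi\circ e^{-\vec H}:T^*M\to M$. The next lemma says that normal geodesics from a fixed point move in the abnormal directions only at second order.

\begin{lem}\label{thm:second}
Let $p\in T_y^*M$, $\eta(t)=\pi e^{(t-1)\vec H}(p)$, $x=\eta(0)$ and $\Acal=\Acal_1(\eta;[0,1])$. Fix a chart centered at $y$. There is a constant $C$ such that, for all $(q,p')$ near $(0,p)$ with $\Psi(q,p')=x$,
\begin{equation}\label{eq:second}
|\langle\xi,q\rangle|\le C|\xi|\big(|q|^2+\dist(p'-p,\Acal)^2\big)\qquad\text{for all }\xi\in\Acal.
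\end{equation}
\end{lem}
\begin{proof}
The sum of a normal lift and an abnormal lift is a normal lift. Hence every $\bar p\in p+\Acal$ gives the same geodesic $\eta$ on $[0,1]$, with the same control. In particular $\Psi(0,\bar p)=x$.

Let $\xi\in\Acal$, and let $\xi_0\in T_x^*M$ be the initial value of the corresponding lift. Apply \eqref{eq:var} on $[0,1]$ to the normal geodesics whose final covector is near $(0,\bar p)$, and pair with $\xi$. The integral disappears, and we obtain
\[
\big\langle\xi_0,\dd\Psi_{(0,\bar p)}(\delta q,\delta p)\big\rangle=\langle\xi,\delta q\rangle .
\]
Now take for $\bar p$ the point of $p+\Acal$ closest to $p'$. In a chart centered at $x$, Taylor's formula at $(0,\bar p)$ gives
\[
0=\langle\xi_0,\Psi(q,p')\rangle=\langle\xi,q\rangle+O\big(|\xi|(|q|^2+|p'-\bar p|^2)\big),
\]
uniformly for $(q,p')$ near $(0,p)$.
\end{proof}

\section{On the semiconcavity of the distance}\label{sec:sc}

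\subsection{Semiconcave functions and minimizing covectors}
A function $f$ is \emph{semiconcave near} a point if, in a chart around that point, $f(q)-C|q|^2$ is concave on a ball for some $C$. The notion does not depend on the chart. Such a function is locally Lipschitz and almost everywhere differentiable. Its superdifferential $\partial^+f$ is nonempty and locally bounded, it has closed graph, and
\begin{equation}\label{eq:sc}
f(q')\le f(q)+\langle p,q'-q\rangle+C|q'-q|^2\qquad\text{for }p\in\partial^+f(q);
\end{equation}
see \cite{CS}. Off the diagonal, $d$ is locally semiconcave if and only if $d^2$ is. From now on, given $x\in M$, we write $f=\frac12d(x,\cdot)^2$.

We say that $p\in T_q^*M$ is a \emph{minimizing covector} if $\Psi(p)=x$ and $H(p)=f(q)$. The normal geodesic on $[0,1]$ with final covector $p$ is then a minimizer from $x$ to $q$. Minimizing covectors form a closed subset of $T^*M$.

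\begin{lem}\label{thm:cov}
If $f$ is semiconcave near $q$, then $\partial^+f(q)$ contains a minimizing covector.
\end{lem}
\begin{proof}
Assume first that $f$ is differentiable at $q$. Let $u$ be a minimizing control on $[0,1]$ from $x$ to $q$, and let $E$ be the end-point map from $x$. The function $J-f\circ E$ is nonnegative and vanishes at $u$, so $\dd J_u=\dd f_q\circ\dd E_u$. By \eqref{eq:var}, the lift with final value $\dd f_q$ is normal. Hence $\dd f_q$ is a minimizing covector. In general, take a limit along points of differentiability.
\end{proof}

\subsection{Prolongation of a minimizer}
In this subsection $\gamma:[0,b]\to M$ is a nonconstant minimizer with $b>1$, and $u$ is its control. We set
\[
x=\gamma(0),\qquad y=\gamma(1),\qquad\Acal^+=\Acal_1(\gamma;[1,b]).
\]
Any interior point of a minimizer can be put in the position of $y$ by rescaling time.

\begin{lem}\label{thm:prol}
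\begin{itemize}
\item[(a)] There are a submanifold $N\ni y$, whose tangent space at $y$ is the annihilator of $\Acal^+$, and a smooth function $g$ on $N$, such that $f\ge g$ on $N$ and $f(y)=g(y)$.
\item[(b)] If $f$ is semiconcave near $y$ and $p\in\partial^+f(y)$, then the lift of $\gamma$ with value $p$ at $t=1$ is normal on $[1,b]$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\bar u=u|_{[1,b]}$. For a control $v$ on $[1,b]$ near $\bar u$, let $q(v)$ be the point from which $v$ steers to $\gamma(b)$. The map $q$ is smooth and $q(\bar u)=y$. By \eqref{eq:var} with $t_0=1$,
\begin{equation}\label{eq:dq}
\dd q_{\bar u}(w)=-\int_1^b\sum_iw_iY_i\,\dd t.
\end{equation}
So the image of $\dd q_{\bar u}$ is the annihilator of $\Acal^+$. Concatenate a minimizing control on $[0,1]$ from $x$ to $q(v)$ with $v$. Since $u$ is minimizing, we get
\begin{equation}\label{eq:barrier}
f(q(v))+J(v)\ge f(y)+J(\bar u).
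\end{equation}

For (a), choose a finite dimensional space $Z$ of controls that $\dd q_{\bar u}$ maps isomorphically onto its image. Let $N$ be the image under $q$ of a small neighborhood of $\bar u$ in $\bar u+Z$, and put $g(q(v))=f(y)+J(\bar u)-J(v)$.

For (b), use \eqref{eq:sc} to replace $f$ in \eqref{eq:barrier} by a smooth upper bound touching $f$ at $y$, with differential $p$. The resulting smooth function of $v$ has a local minimum at $\bar u$. By \eqref{eq:dq}, this gives $u_i(t)=\langle p,Y_i(t)\rangle$ on $[1,b]$.
\end{proof}

The central step is the following. Semiconcavity at an interior point of an abnormal minimizer forces an abnormal covector to be present on one side only.

\begin{prop}\label{thm:central}
Assume that $\Acal^+\ne\{0\}$ and that $f$ is semiconcave near $y$. Then there is a normal geodesic $\eta:[0,b]\to M$ such that:
\begin{enumerate}
\item $\eta|_{[0,1]}$ is a minimizer from $x$ to $y$;
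\item $\eta$ and $\gamma$ coincide on $[1,b]$ and have the same control there;
\item $\Acal^+\not\subset\Acal_1(\eta;[0,1])$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose coordinates $q=(a,z)$ centered at $y$ in which $N=\{z=0\}$, and write covectors as $(\alpha,\zeta)$. Then $\Acal^+=\{\alpha=0\}$. By Lemma~\ref{thm:prol}(a), after enlarging the constant $C>0$ of \eqref{eq:sc}, there is $\ell$ such that
\begin{equation}\label{eq:lower}
f(a,0)\ge f(0)+\langle\ell,a\rangle-C|a|^2
\end{equation}
for small $a$. Comparing with \eqref{eq:sc}, we see that every element of $\partial^+f(0)$ has $\alpha$-component $\ell$.

Let $q_k=(0,z_k)$ with $z_k=(1/k,0,\dots,0)$. By Lemma~\ref{thm:cov} there are minimizing covectors $p_k=(\alpha_k,\zeta_k)\in\partial^+f(q_k)$. Along a subsequence they converge to a minimizing covector $p=(\ell,\zeta)\in\partial^+f(0)$. Let $\eta(t)=\pi e^{(t-1)\vec H}(p)$. Then (1) holds, and (2) follows from Lemma~\ref{thm:prol}(b).

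We first bound $\alpha_k-\ell$ from above. Two applications of \eqref{eq:sc} give
\[
\begin{split}
f(a,0)&\le f(q_k)+\langle\alpha_k,a\rangle-\langle\zeta_k,z_k\rangle+C\big(|a|^2+|z_k|^2\big),\\
f(q_k)&\le f(0)+\langle\zeta,z_k\rangle+C|z_k|^2.
\end{split}
\]
Together with \eqref{eq:lower}, they yield
\[
\langle\ell-\alpha_k,a\rangle-2C|a|^2\le\langle\zeta-\zeta_k,z_k\rangle+2C|z_k|^2 .
\]
The right hand side is $o(1/k)$, because $\zeta_k\to\zeta$. The choice $a=(\ell-\alpha_k)/(4C)$ is admissible for large $k$, and it gives
\begin{equation}\label{eq:upper}
|\alpha_k-\ell|^2=o(1/k).
\end{equation}

Suppose now that (3) fails, so that $\Acal^+\subset\Acal:=\Acal_1(\eta;[0,1])$. Then
\[
\dist(p_k-p,\Acal)\le\dist(p_k-p,\Acal^+)=|\alpha_k-\ell|.
\]
Since $\Psi(q_k,p_k)=x$, we can apply Lemma~\ref{thm:second} with $\xi=(0,(1,0,\dots,0))\in\Acal^+$. We obtain
\[
1/k\le C'\big(1/k^2+|\alpha_k-\ell|^2\big),
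\]
which contradicts \eqref{eq:upper}.
\end{proof}

\subsection{The semiconcavity theorems}

\begin{teo}\label{thm:global}
For a complete smooth sub-Riemannian structure, the following are equivalent:
\begin{itemize}
\item[(a)] the structure is ideal;
\item[(b)] $d$ is locally semiconcave on $M\times M$ minus the diagonal;
\item[(c)] for every $x$, the function $d(x,\cdot)$ is locally semiconcave on $M\setminus\{x\}$.
\end{itemize}
\end{teo}
\begin{proof}
That (a) implies (b) is the theorem of Cannarsa and Rifford; see Proposition~\ref{thm:CR}. Clearly (b) implies (c).

Assume (c), and suppose that $\gamma$ is a nonconstant abnormal minimizer. By Lemma~\ref{thm:prol}(b), $\gamma$ is a normal geodesic on some nontrivial interval. Among the nontrivial compact subintervals of that interval, choose one, $I$, on which the corank is largest. This corank is positive. Restriction of abnormal lifts from $I$ to a nontrivial subinterval is injective, hence bijective by maximality.

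Choose $t_1<t_2<t_3$ in $I$ such that $\gamma|_{[t_1,t_2]}$ is the unique minimizer between its endpoints. Change the time affinely so that $t_1=0$ and $t_2=1$, and put $b=t_3$. By (c), Proposition~\ref{thm:central} applies to $\gamma|_{[0,b]}$, with base point $\gamma(0)$. By uniqueness, the geodesic $\eta$ that it provides equals $\gamma$ on $[0,1]$ and has the same control. But then
\[
\Acal_1(\eta;[0,1])=\Acal_1(\gamma;I)=\Acal^+,
\]
which contradicts part (3) of that proposition.
\end{proof}

\begin{teo}\label{thm:analytic}
Let the structure be complete and real-analytic, and let $x\ne y$. Then $d(x,\cdot)$ is semiconcave near $y$ if and only if no minimizer from $x$ to $y$ is abnormal.
\end{teo}
\begin{proof}
The ``if'' part is contained in Proposition~\ref{thm:CR}. Conversely, suppose that $f$ is semiconcave near $y$ and that $\gamma$ is an abnormal minimizer from $x$ to $y$. Then $f$ is semiconcave near an interior point of $\gamma$ close to $y$. Rescale time so that this point is $\gamma(1)$ and $y=\gamma(b)$. We have $\Acal^+\neq\{0\}$, so Proposition~\ref{thm:central} gives a normal geodesic $\eta$. By part (2), $\Acal^+=\Acal_1(\eta;[1,b])$. By Lemma~\ref{thm:corank}, this space is contained in $\Acal_1(\eta;[0,1])$. This contradicts part (3).
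\end{proof}

\subsection{On a counterexample for the pointwise statements}
Say that $f$ \emph{fails to be semiconcave at} $y$ if the quotient
\begin{equation}\label{eq:diff}
\frac{f(y+v)+f(y-v)-2f(y)}{|v|^2},
\end{equation}
computed in a chart, is unbounded above as $v\to0$. Say that $f$ \emph{fails to be semiconvex at} $y$ if it is unbounded below. In this sense, the identities proposed in \cite{BR} predict that the first failure occurs exactly when an abnormal minimizer ends at $y$. They predict that the second occurs exactly when some minimizer ending at $y$ cannot be prolonged as a minimizer. One example contradicts both.

\begin{teo}\label{thm:pointwise}
There are a complete real-analytic structure of rank three on $\R^5$ and points $x\neq y$ such that:
\begin{itemize}
\item[(a)] there is exactly one minimizer from $x$ to $y$; it is abnormal, and it can be prolonged as a minimizer beyond $y$;
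\item[(b)] in every chart, \eqref{eq:diff} is bounded above and unbounded below as $v\to0$.
\end{itemize}
\end{teo}
\begin{proof}
Use coordinates $(t,w,z)\in\R\times\C\times\C$, and put
\[
r=|w|^2,\qquad G=\frac{1+r}{1+10^4r^2}.
\]
The horizontal curves are those with $\dot z=w^2\dot t$, and the squared speed is $|\dot w|^2+\dot t^2/G$. An analytic orthonormal frame is formed by $\sqrt G\,(\partial_t+w^2\partial_z)$, where $z$ is regarded as a point of $\R^2$, and the two real coordinate fields of $w$. Brackets of length three generate the $z$-directions. Since $G$ is bounded, balls are bounded and the structure is complete. Let $x=0$ and $\gamma(s)=(s,0,0)$. The covector $\dd(\operatorname{Re}z)$ is an abnormal lift of $\gamma$.

For a horizontal curve on $[0,T]$ starting at $x$, put $\delta=\dot t-G$. Then $\dot t^2/G=2\dot t-G+\delta^2/G$, so that
\begin{equation}\label{eq:energy}
2J=2t(T)-T+\int_0^T\Big(|\dot w|^2+1-G+\frac{\delta^2}G\Big)\dd s.
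\end{equation}

\emph{Minimality.} Let $T\in[\pi,3\pi/2]$ and $e=(\pi/T)^2\in[4/9,1]$. Consider a curve ending at $(T,0,0)$. Expand $w$ in the orthonormal sine basis of $[0,T]$, with coefficients $c_k\in\C$, and put $R=\sum_{k\ge2}|c_k|^2$. Then
\[
\int|\dot w|^2\ge e\big(|c_1|^2+4R\big),\qquad \int r=|c_1|^2+R,\qquad\Big|\int w^2\Big|\ge|c_1|^2-R.
\]
Consequently
\begin{equation}\label{eq:wirt}
\int|\dot w|^2\ge\frac{5e}2\int r-\frac{3e}2\Big|\int w^2\Big|.
\end{equation}
The condition $z(T)=0$ reads $\int w^2(G+\delta)=0$. It gives $|\int w^2|\le\int r|1-G|+\int r|\delta|$. Moreover
\[
\tfrac{3e}2\,r|\delta|\le\frac{\delta^2}{2G}+\tfrac98\,r^2G.
\]
Inserting these bounds in \eqref{eq:energy}, we find
\[
2J-T\ge\int\Big(\tfrac{5e}2r+1-G-\tfrac{3e}2r|1-G|-\tfrac98r^2G+\frac{\delta^2}{2G}\Big)\dd s.
\]
Now $G-1\le\min\{r,1/200\}$ and $rG\le1/100$. Where $G\ge1$, the terms not involving $\delta$ add up to at least $r\big(\frac{10}9-1-\frac3{400}-\frac9{800}\big)$. Where $G<1$, they add up to at least $r\big(\frac49-\frac9{800}\big)$. Both quantities are at least $r/20$. Hence $J\ge T/2$, with equality only if $w=0$ and $\delta=0$. So $\gamma|_{[0,T]}$ is the unique minimizer between its endpoints. Taking $y=\gamma(4)$ proves (a).

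\emph{An upper bound near $y$.} Now $T=4$, so that $e<1$. Let $v=(\tau,w_0,z_0)$ be small. For $\alpha\in\C$ with $|\alpha|\le\alpha_0$, consider the horizontal curve from $x$ with
\[
w(s)=\alpha\sin(\pi s/T)+w_0s/T,
\]
and with $\delta$ the constant for which $t(T)=T+\tau$. Then $\delta=O(|\tau|+|\alpha|^2+|w_0|^2)$, and $1-G=-r+O(r^2)$. If $\alpha_0$ is small, \eqref{eq:energy} gives
\[
\begin{split}
J&\le\tfrac T2+\tau-\tfrac T4(1-e)|\alpha|^2+C\big(|\alpha||w_0|+|w_0|^2+\tau^2+|\alpha|^4\big)\\
&\le\tfrac T2+\tau-c|\alpha|^2+C'|v|^2,
\end{split}
\]
with $c>0$. The final value of $z$ is $\int w^2(G+\delta)$. For $v=0$ it equals $\alpha^2\big(T/2+O(|\alpha|^2)\big)$, which winds twice around $0$ as $\alpha$ describes the circle $|\alpha|=\alpha_0$. Hence, for small $v$, some $\alpha$ in the disc gives $z(T)=z_0$. For this $\alpha$ we have $|z_0|\le C(|\alpha|^2+|w_0|^2)$. Since $f\le TJ$ and $f(y)=T^2/2$, we conclude that
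\[
f(y+v)\le f(y)+T\tau-c'|z_0|+C''|v|^2,\qquad c'>0.
\]
Thus $f$ has a smooth upper bound touching it at $y$, and \eqref{eq:diff} is bounded above in every chart. It tends to $-\infty$ along a direction tangent to the $z$-plane.
\end{proof}

\begin{rem}
By Theorem~\ref{thm:analytic}, the function $f$ of this example is not semiconcave in any neighborhood of $y$. The failure is invisible at $y$ itself. This is why Proposition~\ref{thm:central} uses the superdifferentials at the nearby points $q_k$.
\end{rem}

\section{Conjugate points and the exponential map}\label{sec:exp}

Fix $\lambda\in T_x^*M$, and put $\lambda(t)=e^{t\vec H}(\lambda)$ and $\gamma(t)=\pi\lambda(t)$. By homogeneity, $\exp_x(t\lambda')=\pi e^{t\vec H}(\lambda')$ for all $\lambda'\in T_x^*M$. For $t>0$ let
\[
\nu(t)=\dim\Ker\dd(\exp_x)_{t\lambda}.
\]

\subsection{A monotone path at a conjugate instant}
The submanifolds $L_t=e^{t\vec H}(T_x^*M)$ are Lagrangian. Take a chart around $\gamma(1)$, with canonical coordinates $(q,p)$. Any two Lagrangian subspaces have a common Lagrangian complement. So there is a symmetric matrix $S$ such that $\{\delta p=S\delta q\}$ is transversal to $L_1$ at $\lambda(1)$. The coordinates $(q,P)$, with $P=p-Sq$, are again canonical, and $P$ restricts to a local chart on $L_1$.

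Hence there are an interval $I$ around $1$, a ball $\Omega$ around $P(\lambda(1))$, and a smooth family of functions $F_t$ on $\Omega$, such that $L_t$ is locally
\[
\big\{q=\nabla F_t(P):P\in\Omega\big\},\qquad t\in I.
\]
Up to a diffeomorphism of the source, $\nabla F_t$ is the map $\lambda'\mapsto\exp_x(t\lambda')$. Set $A(t)=D^2F_t\big(P(\lambda(t))\big)$. Then $n_0(A(t))=\nu(t)$.

\begin{lem}\label{thm:jacobi}
The path $A$ is cogredient to a monotone path $B=\Phi^TA\Phi$, which is real-analytic if the structure is. If $K_+\neq\{0\}$ for $B$ at $t_0=1$, then $\gamma$ is abnormal on some interval $[1,1+\varepsilon]$. The same holds for $K_-$ and $[1-\varepsilon,1]$.
\end{lem}
\begin{proof}
The linearized flow along $\lambda(t)$ is
\[
\delta\dot q=H_{Pq}\delta q+H_{PP}\delta P,\qquad\delta\dot P=-H_{qq}\delta q-H_{qP}\delta P.
\]
It preserves the tangent spaces $\{\delta q=A(t)\delta P\}$ of the $L_t$. Therefore
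\[
\dot A=H_{PP}+DA+AD^T,\qquad D=H_{Pq}+\tfrac12AH_{qq}.
\]
Let $\dot\Phi=-D^T\Phi$ with $\Phi(1)=\mathrm{Id}$. Then $\dot B=\Phi^TH_{PP}\Phi$, and $H_{PP}=\sum_iX_iX_i^T\ge0$. For an analytic structure we use an analytic chart, and all these objects are analytic.

Suppose that $B(t)v=0$ on an interval, with $v\ne0$, and put $\xi=\Phi v$. Then $A\xi=0$. Also $\dot Bv=0$, so $\langle\xi,X_i\rangle=0$ for all $i$. Using these two facts,
\[
\dot\xi=-H_{qP}\,\xi=-\sum_iu_i\,\xi\circ DX_i,
\]
where $u_i=\langle\lambda(t),X_i\rangle$. By \eqref{eq:adj}, $\xi$ is a nonzero abnormal lift on that interval.
\end{proof}

By Proposition~\ref{thm:onesided}, the one-sided limits $\nu(1^\pm)$ exist and equal $\dim K_\pm$.

\subsection{The Morse--Littauer theorem}
We use the finite dimensional case of the bifurcation theorem of \cite{FPR}. It concerns a smooth family $g_s$, $s\in[0,1]$, of functions near $0\in\R^n$ with $\nabla g_s(0)=0$. If the Hessians of $g_0$ and $g_1$ at $0$ are nondegenerate and have different indices, then there are $s_j\in[0,1]$ and nonzero $v_j\to0$ with $\nabla g_{s_j}(v_j)=0$.

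\begin{teo}\label{thm:ML}
Let $\lambda$ be a critical point of $\exp_x$. Then $\exp_x$ is not injective on any neighborhood of $\lambda$ in each of the following cases:
\begin{itemize}
\item[(a)] $\gamma$ is abnormal on $[0,1]$;
\item[(b)] $\nu(1)>\nu(1^-)+\nu(1^+)$;
\item[(c)] the structure is real-analytic or ideal.
\end{itemize}
Thus, for real-analytic or ideal structures, $\exp_x$ is locally injective exactly at its regular points.
\end{teo}
\begin{proof}
In case (a), $\exp_x$ is constant on the affine space $\lambda+\Acal_0(\gamma;[0,1])$, which has positive dimension.

For (b), assume that $\exp_x$ is injective near $\lambda$. After shrinking $I$ and $\Omega$, the map $\nabla F_t$ is injective on $\Omega$ for every $t\in I$. We claim that all the nondegenerate matrices $D^2F_t(P)$, with $(t,P)\in I\times\Omega$, have the same index $j$. Indeed, join two such points by a segment $(t_s,P_s)$, and consider
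\[
g_s(v)=F_{t_s}(P_s+v)-\langle\nabla F_{t_s}(P_s),v\rangle.
\]
By injectivity, $0$ is the only critical point of $g_s$. The bifurcation theorem then shows that the two indices agree.

Each $\nabla F_t$ is an open map, by invariance of domain. By Sard's theorem its regular points are therefore dense in $\Omega$. Passing to the limit, we get
\[
n^-(A(t))\le j\le n^-(A(t))+\nu(t)\qquad\text{for $t$ near $1$}.
\]
Use the first inequality at $1-\varepsilon$ and the second at $1+\varepsilon$. By Proposition~\ref{thm:onesided} and Lemma~\ref{thm:jacobi},
\[
n^-(A(1))+\nu(1)-\nu(1^-)\le j\le n^-(A(1))+\nu(1^+).
\]
This contradicts (b).

In case (c) we may assume that (a) does not hold. Then no nontrivial arc of $\gamma$ is abnormal. If the structure is analytic, this follows from Lemma~\ref{thm:corank}. If it is ideal and $\gamma$ is nonconstant, it follows because short arcs minimize. If $\gamma$ is constant, the corank does not depend on the interval. By Lemma~\ref{thm:jacobi} we have $\nu(1^\pm)=0$, so (b) holds.
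\end{proof}

\begin{rem}
Condition (b) holds whenever the filtration of $B$ at a critical point has $W_\infty=\{0\}$, a property that can be checked on a finite jet. In the analytic case, Corollary~\ref{thm:twosided} shows that the index then drops by $\sum_k\sigma_{2k-1}=\nu(1)$, even when the first crossing form vanishes.
\end{rem}

\subsection{On a counterexample in the smooth case}

\begin{teo}\label{thm:MLfalse}
There is a complete smooth structure of rank two on $\R^3$ whose exponential map at the origin is injective on a neighborhood of one of its critical points.
\end{teo}
\begin{proof}
Choose a nonzero $\varphi\in C_c^\infty(]0,1[)$. Define $k>0$ and $\beta$ by
\[
k^2\int\varphi^2=\int\varphi'^2,\qquad\beta=\varphi''+k^2\varphi.
\]
Then $\beta\not\equiv0$. With $\sigma(t)=\sin(kt)/k$, integration by parts gives
\begin{equation}\label{eq:orth}
\int\beta\varphi=0,\qquad\int\beta\sigma=0.
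\end{equation}
Fix $T>1$ with $\sigma(T)\ne0$. For a constant $\kappa>k^4/16$, to be chosen later, set
\[
\rho(w)=1-\tfrac12k^2w^2+\kappa w^4,\qquad a(t,w)=\beta(t)w+w^3.
\]
On $\R^3\ni(t,w,z)$ take the frame $X_1=\rho^{-1}(\partial_t+a\,\partial_z)$, $X_2=\partial_w$. It satisfies H\"ormander's condition because $\partial_w^3a=6$. The structure is complete because $\rho$ has a positive lower bound.

\emph{Reduction.} Consider the unit speed geodesics from the origin with initial covector near $\dd t$. Let $p$ and $h$ be the momenta conjugate to $w$ and $z$; the latter is constant. Taking $t$ as independent variable, Hamilton's equations become
\begin{equation}\label{eq:ham}
w'=\frac{\rho\,p}{\sqrt{1-p^2}},\qquad p'=\rho_w\sqrt{1-p^2}-h\,a_w,\qquad z'=a,
\end{equation}
with $w(0)=z(0)=0$ and $p(0)=p_0$. Near the covector $T\,\dd t$ we can use $(t,p_0,h)$ as coordinates on $T_0^*\R^3$, where $t$ is the first coordinate of the endpoint. The exponential map becomes
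\[
(t,p_0,h)\longmapsto\big(t,w(t),z(t)\big).
\]
The solutions of \eqref{eq:ham} are odd in $(p_0,h)$. Write $w=w_1+w_3+O_5$ and $z=z_1+z_3+O_5$, where subscripts denote the order in $(p_0,h)$.

\emph{First order.} We have $w_1''+k^2w_1=-h\beta$, so that $w_1=p_0\sigma-h\varphi$. For $t\ge1$ this gives $w_1(t)=p_0\sigma(t)$, and $z_1(t)=\int\beta w_1=0$ by \eqref{eq:orth}. The differential of the exponential map at $(T,0,0)$ therefore annihilates $\partial_h$. Thus $T\,\dd t$ is a critical point.

\emph{Third order.} At this order $\kappa$ enters \eqref{eq:ham} only through the term $4\kappa w_1^3$ in $p'$. Hence $w_3=w_3^0+\kappa\omega$, where $w_3^0$ does not depend on $\kappa$, and $\omega''+k^2\omega=4w_1^3$. For $t\ge1$ we get
\[
z_3=z_3^0+\kappa\int\beta\omega=z_3^0+4\kappa\int\varphi\,w_1^3,
\]
with $z_3^0$ independent of $\kappa$. Consequently
\[
\partial_hz_3=\partial_hz_3^0-12\kappa\int\varphi^2(p_0\sigma-h\varphi)^2.
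\]
The last integral is a positive definite quadratic form in $(p_0,h)$. For, if $p_0\sigma=h\varphi$ on the open set $\{\varphi\ne0\}$, then $h\beta=0$ there, hence everywhere; so $h=0$ and then $p_0=0$. We can therefore fix $\kappa$ so large that
\[
\partial_hz_3\le-2(p_0^2+h^2)\qquad\text{for all $t$ near $T$}.
\]

\emph{Injectivity.} Since $\sigma(T)\ne0$, we may use $(t,w,h)$ as source coordinates on a box around $(T,0,0)$. In these coordinates the exponential map is $(t,w,h)\mapsto(t,w,Z(t,w,h))$. Both $\partial_hw$ and $\partial_{p_0}z$ are $O_2$. So, on a smaller box,
\[
\partial_hZ=\partial_hz-\frac{\partial_{p_0}z\;\partial_hw}{\partial_{p_0}w}=\partial_hz_3+O_4\le-(p_0^2+h^2)\le-h^2.
\]
Thus $Z$ is strictly decreasing in $h$, and the exponential map is injective on the box.
\end{proof}

\begin{rem}
The geodesic of this example is the $t$-axis. It is abnormal for $t\ge1$ but not on $[0,T]$. At the critical point $\nu(1^-)=\nu(1)=\nu(1^+)=1$, so $K=W_\infty$ and all the partial signatures vanish.
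\end{rem}

\appendix
\section{Semiconcavity in the absence of abnormal minimizers}\label{sec:app}

The following result and its proof are essentially those of \cite{CR}.

\begin{prop}\label{thm:CR}
If no minimizer from $x$ to $y$ is abnormal, then $d^2$ is semiconcave near $(x,y)$ in $M\times M$.
\end{prop}
\begin{proof}Let $(x_j,y_j)\to(x,y)$, and let $u_j$ be minimizing controls on $[0,1]$ from $x_j$ to $y_j$. A subsequence converges weakly to a control $u$ steering $x$ to $y$, and
\[
J(u)\le\lim J(u_j)=\tfrac12d(x,y)^2.
\]
So $u$ is minimizing and the convergence is strong. In particular, the minimizing controls from $x$ to $y$ form a compact set.

Let $u$ be one of them, and denote by $E_{x'}$ the end-point map from $x'$. Choose an $n$-dimensional space $Z$ of controls on which $\dd(E_x)_u$ is invertible. By the implicit function theorem, for $(x',y',u')$ near $(x,y,u)$ there is a unique small $v\in Z$ with $E_{x'}(u'+v)=y'$, and it depends smoothly on the data. Put $\psi_{u'}(x',y')=J(u'+v)$. Then $\psi_{u'}\ge\frac12d^2$, with equality at $(x',y')$ if $u'$ is a minimizing control from $x'$ to $y'$. The second derivatives of $\psi_{u'}$ are bounded near $(x,y)$, uniformly for $u'$ near $u$.

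By the first paragraph, finitely many such neighborhoods contain all the minimizing controls between points close to $x$ and $y$. So, on a small ball around $(x,y)$, the function $\frac12d^2$ is the infimum of a family of smooth functions with uniformly bounded second derivatives. It is therefore semiconcave there.
\end{proof}

\end{document}
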